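\documentclass[10pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{remark}{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\PP}{\mathbb P}
\newcommand{\PPP}{\PP^1\times\PP^1}
\newcommand{\g}{\mathfrak g}
\newcommand{\kk}{\mathfrak k}
\newcommand{\lf}{\mathfrak l}
\newcommand{\ad}{\operatorname{ad}}
\newcommand{\Ad}{\operatorname{Ad}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\dbar}{\bar\partial}
\newcommand{\dz}{\partial_{\bar z}}
\newcommand{\dzeta}{\partial_{\bar\zeta}}
\newcommand{\eps}{\varepsilon}
\newcommand{\jz}{\langle z\rangle}

\title{Calorons with arbitrary gauge group and holonomy,\\ and bundles over $\PPP$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
For every compact connected Lie group $K$ and every holonomy at infinity, framed $K$-calorons are shown to be in bijection with holomorphic $K_\C$-bundles on $\PPP$, trivialized at infinity and carrying a parahoric structure along $\PP^1\times\{0\}$. Equivalently, they are the based rational maps into a flag manifold of the loop group. The bijection is a homeomorphism for each magnetic charge. No boundary condition is assumed beyond finite action.
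\end{abstract}

\section{Introduction.}

Solutions of the anti-self-dual (ASD) Yang--Mills equations on $\R^4$, and on its quotients by translations, tend to be classified by holomorphic data. Framed instantons on $\R^4$ are bundles on a rational surface, trivialized at infinity \cite{Don84a}. Framed monopoles on $\R^3$ are based rational maps from $\PP^1$ to a flag manifold. This is due to Donaldson \cite{Don84b} for $SU(2)$, to Hurtubise \cite{Hur} for the classical groups, and to Jarvis \cite{Jar} for all compact groups and all types of symmetry breaking. Between the two lie the \emph{calorons}, the ASD connections of finite action on $\R^3\times S^1$.

Two observations indicate what their moduli should be. Garland and Murray \cite{GM} view a caloron with gauge group $K$ as a monopole for the loop group of $K$, which leads to the conjecture that calorons are based rational maps into a flag manifold of that loop group. Atiyah \cite{Ati} showed how to read such a map as a bundle on $\PPP$. The flag manifold is determined by the holonomy $h\in K$ around the circle at infinity. The symmetry breaking is called maximal when $h$ is regular.

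Charbonneau and Hurtubise proved the conjecture for $SU(2)$ with maximal symmetry breaking. In \cite{CH1} they identify solutions of Nahm's equations on the circle with rank two bundles having a flag along a line, and in \cite{CH2} they complete the Nahm transform begun by Nye and Singer (see \cite{Nye}). Takayama \cite{Tak} extended the description of the Nahm data to rank $n$, and Cherkis and Hurtubise \cite{ChH} treat the classical groups on multi-Taub--NUT spaces. These results depend on a Nahm transform, and none is available for the exceptional groups. For general $K$, Norbury \cite{Nor} constructs an injection of the based maps into the calorons by a radial method, leaving open its surjectivity and the behaviour of the solutions at infinity. Foscolo and Ross \cite{FR} show by gluing that the expected moduli spaces are non-empty when $h$ is regular. The spaces of maps themselves are studied in \cite{BFG,HM}.

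There is also the question of boundary conditions. When the holonomy has distinct eigenvalues, finite action forces a caloron to be a sum of Dirac monopoles up to $O(r^{-2})$ \cite{CLHS}. Cherkis and Stern \cite{CS} recently removed this hypothesis. They obtain quadratic decay of the curvature, but an error of only $o(r^{-1})$, which need not be integrable along a line.

We prove the conjecture with no restriction on the group or on the holonomy. The terms in the statement are defined in Section \ref{sec:def}.

\begin{theorem}\label{main}
Let $K$ be a compact connected Lie group, with complexification $G$.

1) Every ASD $K$-connection of finite action on $\R^3\times S^1$ admits a framing. That is, outside a compact set it differs by $O(r^{-1-\delta})$, for some $\delta>0$, from a Dirac monopole of some holonomy $h$ and some charge $\gamma$.

2) For every $h\in K$, there is a natural bijection between framed calorons of holonomy $h$ and framed parahoric $G$-bundles of holonomy $h$ on $\PPP$, or equivalently based holomorphic maps $\PP^1\to\mathcal L_h/\mathcal P_h$.

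3) For every $\gamma$, this bijection is a homeomorphism from the calorons of charge $\gamma$ onto the bundles of type $\gamma$.
\end{theorem}

Suppose that $h=e^{2\pi i\mu}$, with $|\alpha(\mu)|<1$ for all roots $\alpha$. The bundles in question are then ordinary $G$-bundles on $\PPP$, trivialized over $\{\infty\}\times\PP^1\cup\PP^1\times\{\infty\}$, with a based reduction along $\PP^1\times\{0\}$ to the parabolic subgroup defined by $\mu$. For $K=SU(2)$ and $h\ne\pm1$ this is the classification of calorons of \cite{CH1,CH2}. For $h=1$ it says that calorons with trivial holonomy, all charges taken together, are in bijection with framed instantons on $\R^4$. The remaining holonomies give the parabolic subgroups of the loop group called exotic in \cite{HM}.

We work directly on $\R^3\times S^1=\C\times\C^*$, in four steps.
\begin{itemize}
\item A framed bundle gives an approximate solution, which we correct to an exact one in Section \ref{sec:tocal}. The exhaustion argument is of the kind used by Bando \cite{Ban}.
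\item A framed caloron gives a framed bundle, by solving the $\dbar$-equation first along $\C^*$ and then along $\C$. This is Section \ref{sec:tobun}.
\item In Section \ref{sec:finite} we show that finite action implies the existence of a framing.
\item In Section \ref{sec:top} we prove continuity and match the topological invariants.
\end{itemize}
The general plan of the first two steps is that of Jarvis for monopoles, and the decomposition by type is the analogue of Murray's stratification \cite{Mur}. When $h$ is not regular, the asymptotic frames of a caloron are ambiguous by polynomials with unipotent values, and it is the normal form of Lemma \ref{normal} that removes the ambiguity. We make no claim about the hyperk\"ahler metric, or about how the spaces for different $\gamma$ fit together topologically in this case.

\section{Framed calorons and framed bundles.}\label{sec:def}

Let $X=\C\times\C^*$ have coordinates $z$ and $w=e^\zeta$, $\zeta=s+it$, and K\"ahler metric $|dz|^2+|d\zeta|^2$. Other lengths of the circle are obtained by scaling. Set $r=(|z|^2+s^2)^{1/2}$. We fix an embedding $K\subset SU(V)$ and treat elements of $G$ and $\g$ as matrices. A \emph{metric} on a holomorphic $G$-bundle is a reduction to $K$. The ASD connections are the Chern connections of the metrics with $\Lambda F=0$.

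Fix $h\in K$, and let $L$, with Lie algebra $\lf$, be the identity component of its centralizer in $G$. We absorb $h$ into the periodicity. A function is \emph{twisted} if $g(z,\zeta+2\pi i)=h\,g(z,\zeta)h^{-1}$. A \emph{frame} of a $G$-bundle is a local section $e$ of its pull-back to the $(z,\zeta)$-space such that $e(z,\zeta+2\pi i)=e(z,\zeta)h^{-1}$. Two frames differ by a twisted function.

A twisted function has a Fourier series $\sum g_m(z,s)e^{imt}$, with $m$ in a fixed discrete subset of $\R$, and its zero mode $g_0$ commutes with $h$. If $g$ is holomorphic in $\zeta$, the terms are multiples of $e^{m\zeta}$. This gives the following principle.
\begin{itemize}
\item[(F)] A twisted function which is holomorphic in $\zeta$, and grows at most polynomially as $s\to+\infty$, has only modes $m\le0$. It converges exponentially to its zero mode. The same holds at $-\infty$, with $m\ge0$. If it is defined for all $\zeta$ and of polynomial growth at both ends, it is independent of $\zeta$.
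\end{itemize}
For a function smooth in $z$ the convergence is locally uniform with all derivatives, since the coefficients can be computed on a fixed circle.

\paragraph{Calorons.}
A \emph{charge} is an element $\gamma\in i\kk$ with $e^{2\pi i\gamma}=1$ and $\Ad_h\gamma=\gamma$. The \emph{model} of charge $\gamma$ is the bundle over $\{r>0\}$ with holomorphic frames $\eps_\pm$ on $\{r\pm s>0\}$, and with metric $H$, given by
\begin{equation}\label{model}
\eps_-=\eps_+z^\gamma,\qquad H(\eps_+)=(r+s)^{-\gamma},\qquad H(\eps_-)=(r-s)^{\gamma}.
\end{equation}
As $\log(r\pm s)$ is harmonic, its Chern connection $A_0$ is ASD. In the unitary frames $\eps_\pm(r\pm s)^{\pm\gamma/2}$ it is the Dirac monopole
\begin{equation}\label{dirac}
A_0=A_\gamma-\frac{i\gamma}{2r}\,dt,
\end{equation}
where $A_\gamma$ is pulled back from the connection on $S^2$ induced by $\gamma$ from the Hopf connection.

For $q\in\frac12\Z$, let $\xi_q$ be the component of a matrix $\xi$ on which $\ad\gamma=2q$. We write $|\xi|_0$ for the norm defined by the model metric. Thus $|\xi_q|_0=(r+s)^{-q}|\xi_q|$ in the frame $\eps_+$, and $|\xi_q|_0=(r-s)^{q}|\xi_q|$ in the frame $\eps_-$. The map $\zeta\mapsto-\zeta$ exchanges the two frames and replaces $(h,\gamma)$ by $(h^{-1},-\gamma)$.

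A \emph{framed caloron} of holonomy $h$ and charge $\gamma$ is an ASD connection $A$ on $X$, together with an isomorphism $\psi$ of $K$-bundles from the model to the bundle of $A$, defined outside a compact set, such that for some $\delta>0$
\begin{equation}\label{framing}
|\nabla_{A_0}^k(\psi^*A-A_0)|\le C_kr^{-1-k-\delta},\qquad k\ge0.
\end{equation}
We may always take $\delta<\frac12$. Its action is finite, since $F_A=O(r^{-2})$. Two maps $\psi,\psi'$ from the model to the same bundle are \emph{asymptotic} if $|\psi^{-1}\psi'-1|_0\to0$ as $r\to\infty$. Framed calorons are identified if there is an isomorphism of connections which makes their framings asymptotic.

\begin{remark}
If $\psi,\psi'$ are any two framings of $A$, then $\psi^{-1}\psi'$ has covariant derivative $O(r^{-1-\delta})$. It therefore converges along rays to a parallel isomorphism over $S^2\times S^1$, which is given by an element of $K$ conjugating $(h',\gamma')$ to $(h,\gamma)$. So the unframed moduli space is the quotient of the framed one by the centralizer of $h$ in $K$.
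\end{remark}

\paragraph{Bundles.}
A \emph{framed parahoric bundle} of holonomy $h$, or \emph{framed bundle} for short, is a holomorphic $G$-bundle $E$ on $\PP^1\times\C^*$ with the following data, for some $S$.
\begin{itemize}
\item[(a)] A holomorphic frame $e_+$ over $\PP^1\times\{s>S\}$.
\item[(b)] Holomorphic frames $e_U$ over $U\times\{s<-S\}$, for $U$ in an open cover of $\PP^1$, whose transition functions have $L$-valued limits as $s\to-\infty$.
\end{itemize}
We impose a basing condition: over $z=\infty$, the frame $e_+$ extends holomorphically to all of $\C^*$, and $e_U^{-1}e_+$ has a limit in $L$ as $s\to-\infty$. Isomorphisms must preserve $e_+$ for large $s$, and the two families of frames $e_U$ must satisfy (b) when taken together.

The limits in (b) define an $L$-bundle on $\PP^1$, the \emph{Levi bundle} of $E$, which the basing condition trivializes at $\infty$. We say that $E$, or its Levi bundle, has \emph{type} $\gamma$ if the Levi bundle is isomorphic, respecting the trivialization at $\infty$, to the bundle with transition function $z^\gamma$. Here and below, a transition function $l$ on $\PP^1$ means that the trivialization over $\C$ is the one near $\infty$ multiplied by $l$.

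Let $\mathcal L_h$ be the group of germs at $s=+\infty$ of twisted holomorphic $G$-valued functions of $\zeta$. Let $\mathcal P_h$ be the subgroup of those which are entire and have a limit in $L$ as $s\to-\infty$. A map $\PP^1\to\mathcal L_h/\mathcal P_h$ is holomorphic if it lifts locally to holomorphic functions $g_U$ on $U\times\{s>S\}$, and based if it sends $\infty$ to the identity coset. We use germs so that the bundles may have jumping lines at any finite $w$, as they do in \cite{BFG,CH1}. Loops on one fixed circle would give only a subset of these bundles; compare \cite{HM}.

\begin{lemma}\label{descr}
1) Framed bundles are in bijection with based holomorphic maps $\PP^1\to\mathcal L_h/\mathcal P_h$.

2) Let $h=e^{2\pi i\mu}$, where $\mu\in i\kk$ and the eigenvalues of $\ad\mu$ lie in $(-1,1)$. Let $P_\mu$ be the parabolic subgroup on whose Lie algebra $\ad\mu\ge0$. Then framed bundles are in bijection with $G$-bundles on $\PPP$, trivialized over $\{\infty\}\times\PP^1\cup\PP^1\times\{\infty\}$, with a reduction to $P_\mu$ along $\PP^1\times\{0\}$ which is the standard one at $(\infty,0)$.
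\end{lemma}

\begin{proof}
This is Atiyah's construction. A map gives a framed bundle by the gluing $e_U=e_+g_U$. For the converse we must replace each $e_U$ by a compatible frame defined on all of $U\times\C^*$. Write $h=e^{2\pi i\mu}$, take $U$ to be a small disc, and extend $E$ across $w=0$ by the single-valued section $e_Uw^\mu$. By the Oka--Grauert principle the extension has a section $e'$ over $U\times\C$. Near $w=0$ we have $e_Uw^\mu=e'g(z)\exp\xi(z,w)$ with $\xi(z,0)=0$. If $\xi'$ is a Taylor polynomial of $\xi$ in $w$ of high enough order, the frame $e'g\exp(\xi')w^{-\mu}$ differs from $e_U$ by a function tending to $1$. This proves 1).

In case 2), $L$ is the centralizer of $\mu$. The modes of a twisted function in the root space $\g_\alpha$ are $m=n+\alpha(\mu)$ with $n\in\Z$, and $m\ge0$ exactly when $n>0$, or $n=0$ and $\alpha(\mu)\ge0$. Hence a twisted $g$ has a limit in $L$ at $-\infty$ if and only if $w^{-\mu}gw^\mu$ extends to $w=0$ with value in $P_\mu$. The sections $e_Uw^\mu$ and $e_+w^\mu$ therefore extend $E$ to $\PPP$ with the stated structure. Conversely, a bundle trivial on $\PP^1\times\{\infty\}$ is trivial on the nearby lines, and the trivialization over $z=\infty$ then determines $e_+$.
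\end{proof}

\section{Two $\dbar$-problems and a normal form.}\label{sec:tools}

Set $\Psi(\xi)=\ad\xi/(e^{\ad\xi}-1)$. For any derivation $D$ and small or nilpotent $\xi$, the equation $De^\xi=-ae^\xi$ is equivalent to $D\xi=-\Psi(\xi)a$. Our first problem is on the cylinders $z=\text{const}$, and norms are taken in the frame $\eps_+$. We write $\jz=(R^2+|z|^2)^{1/2}$.

\begin{lemma}\label{cyl}
Fix $\gamma$, $\delta\in(0,\frac12)$ and $C_0$, and let $R$ be large. For a twisted $\g$-valued function $a$, the equation $\dzeta e^\xi=-ae^\xi$ has a twisted solution, depending smoothly on $a$, in each of the following cases.

1) The domain is $s\ge R$, the point $z$ is arbitrary, and $|a|_0\le C_0r^{-1-\delta}$. Then $|\xi|_0\le Cr^{-\delta}$. If $a$ varies smoothly with $z$ and $|\dz a|_0\le C_0r^{-2-\delta}$, then $|\dz\xi|_0\le C\jz^{-1}r^{-\delta}$.

2) The domain is the whole cylinder, $|z|\ge R$ or $\gamma=0$, and the number $\|a\|=\sup|a|_0+\int\sup_t|a|_0\,ds$ is small. Then $|\xi|_0\le C\|a\|$.

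The constants are independent of $z$.
\end{lemma}

\begin{proof}
We construct a right inverse $T$ of $\dzeta$ which does not depend on $z$. It suffices to work in a joint eigenspace of $\Ad_h$ and $\ad\gamma=2q$. On the mode $m$, the operator $2\dzeta$ is $\partial_s-m$. Let $s_0$ be $R$ or $-\infty$, according to the case, and set
\[
(Tf)_m(s)=\begin{cases}\phantom{-}2\int_{s_0}^s e^{m(s-s')}f_m(s')\,ds',& m<0,\text{ or } m=0\text{ and }q>0,\\[2pt]
-2\int_s^{\infty}e^{m(s-s')}f_m(s')\,ds',&\text{otherwise.}\end{cases}
\]
In terms of $|\cdot|_0$, the integrand acquires the factor $\bigl((r'+s')/(r+s)\bigr)^q$.

Summing geometric series, the modes $m\ne0$ together give convolution with a kernel bounded by $Ce^{-c|s|}\bigl(1+\operatorname{dist}(\zeta,2\pi i\Z)^{-1}\bigr)$, with $c>0$. Now $\partial_s\log(r+s)=1/r$ and $|\partial_s\log r|\le1/r$, so our weights change by at most $e^{C|s-s'|/R}$. For $R$ large, this part of $T$ thus preserves the bounds $|f|_0\le r^{-1-\delta}$ and $|f|_0\le1$, up to a constant.

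For $m=0$ the extra factor is at most $1$, by the choice of the limits of integration. Hence $|Tf|_0\le C\|f\|$ in case 2). In case 1), both $r$ and $r+s$ are comparable to $|z|+s$. For $|f|_0\le r^{-1-\delta}$ the zero mode is then bounded by a multiple of
\[
r^{-q}\int_R^s r'^{\,q-1-\delta}ds'\quad(q\ge\tfrac12)\qquad\text{or}\qquad
r^{-q}\int_s^\infty r'^{\,q-1-\delta}ds'\quad(q\le0).
\]
Both are $O(r^{-\delta})$, because $0<\delta<\frac12$.

It follows that $\xi\mapsto-T(\Psi(\xi)a)$ is a contraction of a ball, for the norm $\sup r^\delta|\xi|_0$ in case 1) and $\sup|\xi|_0$ in case 2). The contraction constant is $O(R^{-\delta})$, respectively $O(\|a\|)$. The fixed point is smooth in $\zeta$ by elliptic regularity. It is smooth in $a$, and so in $z$, by the implicit function theorem, since the norms for nearby $z$ are equivalent. Finally
\[
\dz\xi=-T\bigl(\Psi(\xi)\dz a+(d\Psi_\xi(\dz\xi))a\bigr).
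\]
The last term is absorbed as before, and $r^{-2-\delta}\le\jz^{-1}r^{-1-\delta}$ gives the bound on $\dz\xi$.
\end{proof}

The second problem is on the lines $\zeta=\text{const}$.

\begin{lemma}\label{line}
Let $b(z,\zeta)$ be smooth, twisted, $\g$-valued, holomorphic in $\zeta$, and supported in a fixed disc in $z$. Suppose that $b\to0$ as $s\to+\infty$. For large $s$ there is a twisted $g$, holomorphic in $\zeta$, such that $\dz g=-bg$ on $\PP^1$, $g=1$ at $z=\infty$, and $g\to1$ as $s\to+\infty$. The same holds at $-\infty$.
\end{lemma}

\begin{proof}
Let $\mathcal C$ be convolution with $1/\pi z$. Once $b$ is small, $\xi\mapsto-\mathcal C(\Psi(\xi)b)$ is a contraction for the supremum norm, and we take $g=e^\xi$. The iteration preserves holomorphy in $\zeta$ and twistedness.
\end{proof}

Call a smooth frame $f$ of a holomorphic bundle, over $U\times\{\pm s>S\}$, \emph{adapted} if it is holomorphic in $\zeta$, and $\dbar f=fb\,d\bar z$ with $b\to0$ as $s\to\pm\infty$. For any frame holomorphic in $\zeta$, the function $b$ is holomorphic in $\zeta$, since $\dbar^2=0$.

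\begin{lemma}\label{holo}
Let $f_\pm$ be adapted frames at the two ends. Let $e$ be a smooth frame on $U\times\C^*$, holomorphic in $\zeta$, such that $e^{-1}f_+\to1$ at $+\infty$ and $e^{-1}f_-\to l(z)\in L$ at $-\infty$. Then $e$ and $l$ are holomorphic.
\end{lemma}

\begin{proof}
Write $\dbar e=e\beta\,d\bar z$ and $f_\pm=eg_\pm$. Then $\beta=g_\pm b_\pm g_\pm^{-1}-(\dz g_\pm)g_\pm^{-1}$. By (F), $\beta$ tends to $0$ at $+\infty$ and to $-(\dz l)l^{-1}$ at $-\infty$. Being holomorphic in $\zeta$, it vanishes.
\end{proof}

We turn to the Levi bundle. Let $N_\pm=\exp\bigoplus_{\pm q>0}\lf_q$, and let $Z$ be the centralizer of $\gamma$ in $L$. A holomorphic $L$-valued function $l$ on $|z|>R$ is \emph{normal} if
\begin{equation}\label{normaleq}
lz^{-\gamma}\to1\quad\text{and}\quad z^{-\gamma}l\to1\qquad\text{as }z\to\infty.
\end{equation}
Such functions are familiar from the generalized slices in the affine Grassmannian \cite{BFN}.

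\begin{lemma}\label{normal}
1) An $L$-bundle on $\PP^1$, trivialized at $\infty$, has exactly one type $\gamma$.

2) Extend the trivialization at $\infty$ to $|z|>R$. There is then a unique trivialization over $\C$ for which the transition function is normal.

3) Let $l$ be holomorphic on $|z|>R$, with $|z|^{-\gamma/2}\,lz^{-\gamma}\,|z|^{\gamma/2}\to1$. There are polynomial maps $p_\pm\colon\C\to N_\pm$, with $\deg(\log p_\pm)_q<|q|$, such that $p_+^{-1}lp_-$ is normal.

4) If $l$ and $p_+^{-1}lp_-$ are both normal, with $p_\pm\colon\C\to N_\pm$ entire, then $p_\pm=1$.
\end{lemma}

\begin{proof}
1) By Grothendieck's theorem \cite{Gro} we can take the transition function to be $g(z)z^{\gamma_0}$, with $g$ holomorphic at $\infty$ and $\gamma_0$ a charge. Write $g(\infty)=kp$, where $k\in L\cap K$ and $p$ lies in the parabolic subgroup on which $z^{-\gamma_0}pz^{\gamma_0}$ is polynomial. Changing the trivialization over $\C$, we reach $g(z)g(\infty)^{-1}z^\gamma$ with $\gamma=\Ad_k\gamma_0$. So the bundle has type $\gamma$.

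If it also has type $\gamma'$, there is an entire $p$ with $z^\gamma pz^{-\gamma'}\to1$. Let $\pi_a,\pi'_b$ be the spectral projections of $\gamma,\gamma'$ on $V$. The function $\pi_ap\pi'_b=z^{b-a}(\pi_a\pi'_b+O(z^{-1}))$ is entire, so $\pi_a\pi_b'=0$ for $b<a$. By symmetry $\pi'_b\pi_a=0$ for $a<b$. The projections are self-adjoint, so $\gamma=\gamma'$.

For the rest we use the open cell $N_+ZN_-$, which is invariant under multiplication by $z^\gamma$ on either side. Write $l=n_+n_0z^\gamma n_-$. Comparing with the decompositions of $lz^{-\gamma}$ and $z^{-\gamma}l$, one sees that $l$ is normal if and only if $n_+$, $n_0$ and $n_-$ all tend to $1$. Liouville's theorem now gives 4). Note also that an $N_\pm$-valued function meromorphic at $\infty$ is the product, in either order, of a polynomial one and one tending to $1$. This follows by induction on $|q|$, multiplying at each stage by the exponential of minus the polynomial part of the lowest component of the logarithm that does not decay.

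2) We may assume $lz^{-\gamma}\to1$. Then $n_+,n_0\to1$ and $n_-$ is meromorphic at $\infty$. We absorb the polynomial factor of $n_-$ into the trivialization. If $l$ and $lp$ are both normal with $p$ entire, then $p\to1$, so $p=1$.

3) The factors of $|z|^{-\gamma/2}lz^{-\gamma}|z|^{\gamma/2}$ tend to $1$. This says that $n_0\to1$ and $(\log n_\pm)_q=o(|z|^{|q|})$. The latter condition is preserved by products, so the polynomials removed in the induction have the stated degrees.
\end{proof}

\section{From bundles to calorons.}\label{sec:tocal}

Let $E$ be a framed bundle of type $\gamma$. We first compare it with the model.

There is a holomorphic frame $e_\infty$ on $\{R<|z|\le\infty\}\times\C^*$, for $R$ large, such that $e_\infty^{-1}e_+\to1$ as $s\to+\infty$, and $e_\infty^{-1}e_U$ has an $L$-valued limit as $s\to-\infty$. By (F) it is unique. To construct it, take $U\ni\infty$, and multiply $e_U$ by a function of $\zeta$ so that it agrees over $z=\infty$ with the extension of $e_+$. For $z$ near $\infty$, choose a smooth frame $f$ equal to $e_+$ for $s\gg0$, to $e_U$ for $s\ll0$, and to that extension over $z=\infty$. Then $f^{-1}\dzeta f$ is supported in a bounded range of $s$ and vanishes at $z=\infty$. Lemma \ref{cyl}(2), with $\gamma=0$, gives a frame $fe^\xi$ holomorphic in $\zeta$, with $\xi$ bounded and small. We multiply it by the limit of $e^{-\xi}$ at $+\infty$ and apply Lemma \ref{holo}. Note that $e_\infty=e_+$ over $z=\infty$.

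The frame $e_\infty$ trivializes the Levi bundle on $|z|>R$. Let $l$ be the normal transition function of Lemma \ref{normal}(2). Cover the disc $|z|\le2R$ by finitely many small sets $U$, and multiply each $e_U$ by a function of $z$ so that it induces the corresponding trivialization over $\C$. With $S$ large, we have holomorphic maps from the model to $E$ given by
\begin{equation}\label{charts}
\begin{aligned}
\eps_+&\mapsto e_\infty&&\text{on }\{|z|>R,\ s>-r/2\},\\
\eps_-&\mapsto e_\infty l&&\text{on }\{|z|>R,\ s<r/2\},\\
\eps_+&\mapsto e_+&&\text{on }\{|z|<2R,\ s>S\},\\
\eps_-&\mapsto e_U&&\text{on }U\times\{s<-S\}.
\end{aligned}
\end{equation}
Their domains cover the complement of a compact set.

The first two maps differ by $lz^{-\gamma}$, on a region where $r+s$ and $|z|$ are comparable to $r$. By \eqref{normaleq}, the block of $l-z^\gamma$ from the $b$-eigenspace of $\gamma$ to the $a$-eigenspace is $O(|z|^{\min(a,b)-1})$. Its contribution to $|lz^{-\gamma}-1|_0$ is therefore $O(r^{-1-|a-b|/2})$. By Cauchy's estimates, the $k$-th covariant derivative of $lz^{-\gamma}-1$ is $O(r^{-1-k})$. On all other overlaps $z$ is bounded, and by (F) the maps differ by $1+O(e^{-c|s|})$, with all derivatives.

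We patch the maps by interpolating each difference $g$ through $\exp(\chi\log g)$. The cut-off $\chi$ is a function of $s/r$ on the first overlap, and of $z$ on the others. The result is a smooth isomorphism $\varphi$ from the model to $E$, outside a compact set, with
\begin{equation}\label{approx}
\varphi^*\dbar_E=\dbar_0+a,\qquad|\nabla^ka|_0\le C_kr^{-2-k}.
\end{equation}
Different choices give asymptotic maps $\varphi$.

We say that a framed caloron $(A,\psi)$ of charge $\gamma$ \emph{corresponds} to $E$ if there is an isomorphism of $E|_X$ with the holomorphic bundle defined by $A$, under which $\psi$ and $\varphi$ are asymptotic.

\begin{theorem}\label{exist}
Exactly one framed caloron corresponds to $E$.
\end{theorem}

We use three standard facts about Hermitian metrics $H_0$ and $H=H_0e^\eta$ on a holomorphic vector bundle. Here $\Delta$ is the sum of the second derivatives.
\begin{itemize}
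\item On a compact K\"ahler manifold with non-empty boundary, there is a unique $H$ with $\Lambda F_H=0$ and $H=H_0$ on the boundary. It is the limit of the heat flow starting at $H_0$ \cite{Don92}.
\item One has $\Delta\log\tr e^{\pm\eta}\ge-C(|\Lambda F_H|+|\Lambda F_{H_0}|)$ \cite[Lemma 3.1]{Sim}. By convexity the same bound holds for $\Delta\sigma$, where
\[\sigma=\log\frac{\tr e^\eta+\tr e^{-\eta}}{2\dim V}\ge0.\]
\item Suppose $\Lambda F_H=0$ and $\tr\eta=0$ on the unit ball of $\C^2$. Bounds on $\eta$, and on $F_{H_0}$ with its covariant derivatives, give bounds on all covariant derivatives of $\eta$ on the ball of radius $\frac12$ (\cite[Proposition 1]{BS}, in the form of \cite[Theorem C.1]{JW}).
\end{itemize}

\begin{proof}
Transport the model metric by $\varphi$, and extend it to a metric $H_0$ on $E|_X$, which is possible as $G/K$ is contractible. Its Chern connection is $A_0+a-a^*$ at infinity. So \eqref{approx} gives $\Lambda F_{H_0}=O(r^{-3})$ and $\nabla^kF_{H_0}=O(r^{-2-k})$.

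Solve the Dirichlet problem on $\{r\le\rho\}$ for the vector bundle with fibre $V$. The heat flow is tangent to the closed submanifold of reductions to $K$, and is parabolic there. By uniqueness it stays there, so the solution $H_\rho=H_0e^{\eta_\rho}$ is a reduction to $K$. A computation gives
\[-\Delta(1+r^2)^{-1/4}\ge\tfrac14(1+r^2)^{-5/4}.\]
The maximum principle therefore yields $\sigma\le C(1+r^2)^{-1/4}$, and so $|\eta_\rho|\le C(1+r)^{-1/4}$, with $C$ independent of $\rho$. By the interior estimate, a subsequence converges smoothly on compact sets to a metric $H=H_0e^\eta$ with $\Lambda F_H=0$ and the same bound.

Given a point with $r$ large, lift to the universal cover $\C^2$, and rescale the ball of radius $r/2$ about it to the unit ball. The curvature of $H_0$ and its derivatives are then bounded independently of the point, and hence so are all derivatives of $\eta$. Interpolating with $|\eta|\le Cr^{-1/4}$ gives $|\nabla^k\eta|\le C_kr^{-k-1/5}$. Thus $\psi=e^{-\eta/2}\varphi$ is an isometry from the model to $(E,H)$. It is asymptotic to $\varphi$ and satisfies \eqref{framing} with $\delta=\frac15$.

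Two framed calorons corresponding to $E$ give two metrics on $E|_X$ with $\Lambda F=0$, for which $\sigma\to0$ at infinity. As $\sigma$ is subharmonic, it vanishes. The metrics are then equal, and the framings are asymptotic.
\end{proof}

\section{From calorons to bundles.}\label{sec:tobun}

\begin{theorem}\label{converse}
Every framed caloron of charge $\gamma$ corresponds to exactly one framed bundle of type $\gamma$.
\end{theorem}

\begin{proof}
Identify the bundle with the model by $\psi$ outside a compact set. Then $\dbar_A=\dbar_0+a_{\bar z}d\bar z+a_{\bar\zeta}d\bar\zeta$, where $a$ obeys the bounds \eqref{framing}. Take $R$ large.

\emph{Step 1: adapted frames.} Lemma \ref{cyl}(1), applied to $a_{\bar\zeta}$, gives a frame $f=\eps_+e^\xi$ on $\C\times\{s\ge R\}$, holomorphic in $\zeta$. We have $\dbar_Af=fb\,d\bar z$, with
\[
b=e^{-\xi}\dz e^\xi+e^{-\xi}a_{\bar z}e^\xi,\qquad|b|_0\le C\jz^{-1}r^{-\delta}.
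\]
By (F), $b$ converges to its zero mode $b^0(z)\in\lf$, which obeys the same bound for each $s\ge R$:
\[(r+s)^{-q}|b^0_q(z)|\le C\jz^{-1}r^{-\delta}.\]
Letting $s\to\infty$ shows that $b^0_q=0$ for $q\le0$. Taking $s=R$ shows that $b_q^0=O(\jz^{q-1-\delta})$ for $q>0$.

We now solve $\dz e^\theta=-b^0e^\theta$, with $e^\theta\in N_+$ and $\theta_q=O(\jz^{q-\delta})$. The $q$-component of $\Psi(\theta)b^0$ involves only the $\theta_{q'}$ with $q'<q$, and is $O(\jz^{q-1-\delta})$ by induction. So it suffices to solve $\dz v=u$, with $v=O(\jz^\kappa)$, when $u=O(\jz^{\kappa-1})$ and $\kappa=q-\delta$. As $\kappa$ is positive and not an integer, this is achieved by
\[
v(z)=\frac1\pi\int_\C u(y)\Bigl(\frac1{z-y}+\mathbf 1_{|y|>1}\sum_{0\le j<\kappa}\frac{z^j}{y^{j+1}}\Bigr)d^2y,
\]
as one sees by splitting the integral at $|y|=2|z|$. Since $q>\delta$, we get $|\theta|_0\le Cr^{-\delta}$. The frame $f_+=fe^\theta$ is adapted. Doing the same at the other end, we have adapted frames on $\C\times\{\pm s>R\}$ with
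\begin{equation}\label{fpm}
|\eps_\pm^{-1}f_\pm-1|_0\le Cr^{-\delta}.
\end{equation}

\emph{Step 2: the frame $e_\infty$.} For $|z|\ge R$ we have $\|a_{\bar\zeta}\|\le C|z|^{-\delta}$. Lemma \ref{cyl}(2) gives a frame $f_0$ on the whole cylinder, holomorphic in $\zeta$, with $|\eps_+^{-1}f_0-1|_0\le C|z|^{-\delta}$. Write
\[f_+=f_0g_+,\qquad f_-=f_0z^\gamma g_-.\]
The functions $g_\pm$ are holomorphic in $\zeta$, and $|g_\pm-1|_0\le C|z|^{-\delta}$ in the frames $\eps_\pm$. By (F) they converge to their zero modes $\lambda_\pm(z)$. These satisfy the same bound, and so lie in $L$. The bound extends to $\pm s\ge0$, because the weights are comparable for $|s|\le R\le|z|$. Set
\[e_\infty=f_0\lambda_+,\qquad l=\lambda_+^{-1}z^\gamma\lambda_-.\]
Then $e_\infty^{-1}f_+\to1$ at $+\infty$ and $e_\infty^{-1}f_-\to l$ at $-\infty$. By Lemma \ref{holo}, $e_\infty$ and $l$ are holomorphic. Moreover
\begin{equation}\label{einf}
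\begin{aligned}
|\eps_+^{-1}e_\infty-1|_0&\le C|z|^{-\delta}&&\text{for }s\ge0,\\
|\eps_-^{-1}e_\infty l-1|_0&\le C|z|^{-\delta}&&\text{for }s\le0.
\end{aligned}
\end{equation}

\emph{Step 3: normalization.} At $s=0$, the two estimates \eqref{einf} give $|lz^{-\gamma}-1|_0\to0$. This is the hypothesis of Lemma \ref{normal}(3). The polynomials $(\log p_\pm)_q$ it provides have degree at most $|q|-\frac12$, so $|p_\pm-1|_0=O(r^{-1/2})$ on $\pm s\ge0$. Replace $f_\pm$, $e_\infty$, $l$ by $f_\pm p_\pm$, $e_\infty p_+$, $p_+^{-1}lp_-$. The frames $f_\pm$ remain adapted, \eqref{fpm} and \eqref{einf} remain true, and $l$ is now normal.

\emph{Step 4: the framed bundle.} Extend the bundle over $z=\infty$ by means of $e_\infty$. For large $s$, patch $f_+$ to $e_\infty$ on $R<|z|<2R$ with a cut-off in $z$. This gives an adapted frame over $\PP^1$, whose $b$ is supported in $|z|\le2R$. Lemma \ref{line} corrects it to a holomorphic frame $e_+$, equal to $e_\infty$ over $z=\infty$. At the other end, cut off the $b$ of $f_-$ outside $|z|\le3R$. Lemma \ref{line} then corrects $f_-$ to a holomorphic frame $e_-$ over $|z|<3R$.

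Take $e_-$ and $e_\infty$ as the frames $e_U$. We obtain a framed bundle $E$, whose Levi bundle has the normal transition function $l$. It has type $\gamma$, and $e_\infty$ is its frame from Section \ref{sec:tocal}. Compare the maps \eqref{charts} with $\psi$. As $|z|\to\infty$ they are asymptotic to $\psi$ uniformly in $s$, by \eqref{einf}. For $z$ bounded and $s\to\pm\infty$, the frames in \eqref{charts} differ from $f_\pm$ by $1+O(e^{-c|s|})$, and \eqref{fpm} applies. Hence $(A,\psi)$ corresponds to $E$.

\emph{Step 5: uniqueness.} Suppose that it also corresponds to $E'$. Then $E$ and $E'$ are identified holomorphically over $X$, with $\varphi$ and $\varphi'$ asymptotic. For each $z\in\C$ we have $|e_+^{-1}e_+'-1|_0\to0$ as $s\to+\infty$. By (F), $e_+^{-1}e_+'$ has a limit $p_+(z)$, entire in $z$, and
\[(r+s)^{-\gamma/2}p_+(r+s)^{\gamma/2}\to1.\]
This means that $p_+\in N_+$. Likewise the frames $e_U$ and $e_U'$ are compatible at $-\infty$, and the two normal trivializations of the Levi bundle over $\C$ differ by an entire function $p_-\colon\C\to N_-$.

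The function $e_\infty^{-1}e_\infty'$ is bounded at both ends, so it equals $p_+(z)$. Therefore $l'=p_+^{-1}lp_-$, and Lemma \ref{normal}(4) gives $p_\pm=1$. Thus $e_\infty'=e_\infty$, and the identification extends over $z=\infty$. Now $e_+^{-1}e_+'$ is holomorphic on each line $\PP^1\times\{\zeta\}$ and equals $1$ at $z=\infty$. So $e_+=e_+'$, and $E\cong E'$.
\end{proof}

Theorems \ref{exist} and \ref{converse}, with Lemmas \ref{descr} and \ref{normal}(1), prove part 2) of Theorem \ref{main}.

\section{Finite action: the existence of a framing.}\label{sec:finite}

\begin{theorem}\label{finite}
Every ASD $K$-connection $A$ on $X$ with $F_A\in L^2$ has a framing, for some $h$ and $\gamma$.
\end{theorem}

The quadratic decay obtained in Step 4 below is due to Cherkis and Stern \cite{CS}, who also extract a Higgs field from the low modes of $\nabla_t$. We give a short proof, in the gauge needed for Step 5, where the rate of convergence is found.

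We use Uhlenbeck's estimate \cite{DK}: if an ASD connection on a ball of radius $\rho$ in $\R^4$ has $\|F\|_{L^2}$ below a fixed constant, then $|\nabla^kF|\le C_k\rho^{-2-k}\|F\|_{L^2}$ on the ball of radius $\rho/2$. In particular $F_A$ and its derivatives tend to $0$ at infinity.

\begin{proof}
\emph{Step 1: the holonomy.} Let $x=(x_1,x_2,x_3)\in\R^3$. Any character of $K$, evaluated on the holonomy around $\{x\}\times S^1$, is a function on $\R^3$ with gradient at most $C\int_{S^1}|F_A|$. The gradient is bounded and in $L^2$. So the function is Lipschitz and, up to a constant, in $L^6$; hence it has a limit at infinity. Thus the conjugacy class of the holonomy converges.

\emph{Step 2: a gauge.} Let parallel transport around the circle send a point $p$ of the principal bundle to $p\,\mathrm{hol}(p)^{-1}$, and let $h$ represent the limiting class of $\mathrm{hol}$. Let $K_h$ be its centralizer in $K$. By the slice theorem for conjugation, the points $p$ over $t=0$ with
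\[\mathrm{hol}(p)=h\,e^{2\pi\Phi(p)},\qquad\Phi(p)\in\operatorname{Lie}K_h\text{ small},\]
form a $K_h$-bundle $Q$ over the exterior of a ball in $\R^3$. The section $\Phi$ of $\ad Q$ tends to $0$. Transport a local section of $Q$ in the $t$-direction and multiply by $e^{t\Phi}$. This gives a frame, in which
\[A=\bar A+c,\qquad\bar A=B+\Phi\,dt.\]
Here the zero mode $B$ is a connection on $Q$, and $c=\sum c_jdx_j$ is twisted with no zero mode. Since $F_A$ and its derivatives are bounded, so are $B$, $\Phi$, $c$ and all their derivatives, in suitable local sections over unit balls.

Let $\nabla$ be the covariant derivative of $\bar A$. The operator $\nabla_t=\partial_t+\ad\Phi$ preserves the modes, and on the non-zero modes it has a uniformly bounded inverse for large $r$. We have
\[(F_A)_{jt}=\nabla_j\Phi-\nabla_tc_j.\]
Separating the modes shows that $\nabla\Phi$, $\nabla_tc$ and $c$ tend to $0$. So does $F_{\bar A}$, which is the zero mode of $F_A-c\wedge c$.

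\emph{Step 3: decay of $c$.} The ASD equation, and the $dt$-component of $d_A^*F_A=0$, read
\begin{gather}
F_{\bar A}^++d^+_{\bar A}c+(c\wedge c)^+=0,\label{asd}\\
\textstyle\sum_j\bigl(\nabla_j\nabla_j\Phi-\nabla_t\nabla_jc_j+2[c_j,\nabla_j\Phi]-[c_j,\nabla_tc_j]\bigr)=0.\label{ym}
\end{gather}
Their non-zero modes show that, in $L^2$ of each circle, $d^+_{\bar A}c$ and $d_{\bar A}^*c$ are $o(1)$ times $c$. Let $\chi$ be a function on $\R^3$ supported in $r>R$. The Weitzenb\"ock formula gives
\begin{align*}
\|\chi c\|^2\le C\|\nabla(\chi c)\|^2
&\le C\bigl(\|d^+_{\bar A}(\chi c)\|^2+\|d_{\bar A}^*(\chi c)\|^2\bigr)+o(1)\|\chi c\|^2\\
&\le C\bigl\||d\chi|\,c\bigr\|^2+o(1)\|\chi c\|^2,
\end{align*}
where $o(1)$ refers to $R\to\infty$. Fix $R$ large and $\epsilon>0$ small, and take for $\chi$ the function $e^{-\epsilon|x-x^0|}$, cut off in $R<r<R+1$. All terms but the one from the cut-off are absorbed on the left. So the $L^2$ norm of $c$ near $x^0$ is $O(e^{-\epsilon|x^0|})$. By interpolation, $c$ and all its derivatives decay exponentially.

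\emph{Step 4: quadratic decay.} By the zero modes of \eqref{asd} and \eqref{ym}, the pair $(B,\Phi)$ satisfies the Bogomolny equation, and $\sum\nabla_j\nabla_j\Phi=0$, up to exponentially small errors. Hence $\Delta|\Phi|\ge-Cr^{-4}$ weakly. As $\Phi\to0$, comparison with a multiple of $r^{-1}-r^{-2}$ gives $|\Phi|\le C/r$. Integrating $\Delta|\Phi|^2=2|\nabla\Phi|^2+O(e^{-\epsilon r})$ against a cut-off, we find
\[\int_{|y-x|<|x|/4}|\nabla\Phi|^2\,d^3y\le C/|x|.\]
Now $|F_A|\le C|\nabla\Phi|$ up to exponentially small terms. So on the universal cover, a ball of radius $\kappa r$ centred at distance $r$ carries action at most $C\kappa+o(1)$. For a small fixed $\kappa$, Uhlenbeck's estimate gives $\nabla^kF_A=O(r^{-2-k})$. The same then holds for $F_B$ and $\nabla\Phi$.

\emph{Step 5: the rate.} Put $B$ in radial gauge, and set $\tau=\log r$ and $u=r\Phi$. Then $(B,u)$ is a path of pairs on the unit sphere, and $F_B$ and $u$ are bounded with all covariant derivatives. Call a term negligible if it decays, with all derivatives, faster than any exponential of $\tau$. For a suitable orientation of $S^2$, the Bogomolny equation says that, up to negligible terms,
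\[
(\dot B,\dot u)=v:=(-{*d_Bu},\ u+*F_B).
\]
Here $v$ is the gradient of the gauge invariant functional $W=\int_{S^2}\bigl(\langle u,*F_B\rangle+\frac12|u|^2\bigr)$. As $W$ is bounded along the path, $\int\|v\|^2d\tau<\infty$, and so $v\to0$ with all derivatives. The Hessian of $W$ is the symmetric operator
\[
\mathcal H(\beta,f)=\bigl(-{*(d_Bf+[\beta,u])},\ f+*d_B\beta\bigr).
\]

We claim that at a critical point, a vector $(\beta,f)\in\ker\mathcal H$ which is orthogonal to the gauge orbit must vanish. Orthogonality means that $d_B^*\beta=[u,f]$. As $u$ is parallel, the equations split along $\ker\ad u$ and its orthogonal complement. The bundle $\ker\ad u$ is flat, since $*F_B=-u$, and hence trivial. There $df=0$ and $f=-{*d\beta}$, so $f=0$ by Stokes' theorem. Then $\beta$ is a harmonic form on $S^2$, so $\beta=0$. On the complement, write $f=[u,\xi]$. The equation $d_Bf+[\beta,u]=0$ gives $\beta=d_B\xi$. So $(\beta,f)$ is tangent to the gauge orbit, and vanishes. This proves the claim.

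Every sequence $\tau_\nu\to\infty$ has a subsequence along which $(B,u)$ converges smoothly, modulo gauge, to a critical point. The operator $\mathcal H$ together with the orthogonality condition has injective symbol. The elliptic estimate and the claim therefore give a $\lambda>0$ such that, for large $\tau$, the norm of $\mathcal H$ applied to any vector orthogonal to the gauge orbit is at least $\lambda$ times the norm of that vector. The gradient $v$ is such a vector. Also $\dot v=\mathcal Hv$ up to negligible terms, and $\dot{\mathcal H}$ is an algebraic operator tending to $0$. Hence, up to negligible terms,
\[
\frac{d^2}{d\tau^2}\|v\|^2=4\|\mathcal Hv\|^2+2\langle v,\dot{\mathcal H}v\rangle\ge\lambda^2\|v\|^2.
\]
Since $\|v\|$ is bounded, the maximum principle gives $\|v\|^2=O(e^{-\lambda\tau})$. By interpolation, $v$ and all its derivatives are $O(e^{-\delta\tau})$ for some $\delta>0$. So $(B,u)$ converges at this rate, with all derivatives, to a critical point $(B_\infty,u_\infty)$.

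The connection $B_\infty$ has parallel curvature, so it is induced from the Hopf connection by a homomorphism $S^1\to K_h$. Thus $B_\infty+u_\infty\,dt/r$ is the model \eqref{dirac} for some charge $\gamma$, and
\[A-A_0=c+(B-B_\infty)+(u-u_\infty)\,dt/r\]
satisfies \eqref{framing}.
\end{proof}

\section{Continuity and charges.}\label{sec:top}

Fix $h$ and $\gamma$. Framed calorons $(A_\nu,\psi_\nu)$ \emph{converge} to $(A,\psi)$ if, for suitable representatives, $\psi_\nu=\psi$ outside a fixed compact set, $A_\nu\to A$ in $C^\infty_{loc}$, and \eqref{framing} holds with $\delta$ and $C_k$ independent of $\nu$.

Framed bundles $E_\nu$ \emph{converge} to $E$ if, after smooth identifications over larger and larger compact subsets of $\PP^1\times\C^*$, the $\dbar$-operators and the frames $e_+,e_U$ converge in $C^\infty_{loc}$. The number $S$ and the cover are to be independent of $\nu$. In the situation of Lemma \ref{descr}(2) this is the usual analytic topology.

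\begin{theorem}\label{homeo}
The bijection between framed calorons of charge $\gamma$ and framed bundles of type $\gamma$ preserves convergence in both directions.
\end{theorem}

\begin{proof}
Let $E_\nu\to E$. The frames $e_\infty$ converge, by Lemma \ref{cyl}. By the maximum principle, the transition functions between our frames converge uniformly on half-cylinders. The estimates from (F) are therefore uniform, and the Levi bundles converge.

Next, glue the Levi bundle over $\C$ to the trivial bundle on $|z|>R$ by means of $e_\infty z^\gamma$. Since $z^{-\gamma}l\to1$, the resulting bundle on $\PP^1$ is trivial, and the normal trivialization is its unique trivialization that is standard at $\infty$. This depends continuously on the $\dbar$-operator, by the contraction used in Lemma \ref{line}.

So we may choose $\varphi_\nu\to\varphi$, with uniform constants in \eqref{approx}, and convergent metrics $H_0$. All estimates in the proof of Theorem \ref{exist} are then uniform. Any subsequence of the calorons has a further subsequence converging to a framed caloron which corresponds to $E$. As there is only one, the whole sequence converges.

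Conversely, let $(A_\nu,\psi_\nu)\to(A,\psi)$. After decreasing $\delta$, the forms $a_\nu$ converge in all the weighted norms \eqref{framing}, and one $R$ serves for all $\nu$. Each object in Steps 1--4 of the proof of Theorem \ref{converse} is the fixed point of a uniform contraction, the value of a bounded integral operator, a zero mode, or, in the case of $p_\pm$, a continuous function of finitely many Laurent coefficients. So $e_+$, $e_-$ and $e_\infty$ converge, smoothly by elliptic regularity. Identifying the bundles near $z=\infty$ by means of $e_\infty$, we get $E_\nu\to E$.
\end{proof}

With Theorem \ref{finite}, this completes the proof of Theorem \ref{main}.

It remains to identify the second Chern number. Let $K$ be simple and simply connected, with highest root $\vartheta$. Normalize the invariant form by $\langle\vartheta^\vee,\vartheta^\vee\rangle=2$, so that a basic instanton has action $8\pi^2$.

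\begin{lemma}\label{action}
In the situation of Lemma \ref{descr}(2), let $E$ have type $\gamma$ and second Chern number $k$. The corresponding caloron has action $8\pi^2(k+\langle\mu,\gamma\rangle)$.
\end{lemma}

\begin{proof}
In single-valued unitary frames the model is $A_\gamma+i(\mu-\gamma/2r)\,dt$. Let $A'$ be a connection on $E|_X$ which equals $A_\gamma$, through $\varphi$, outside a compact set. By \eqref{framing}, only the model contributes to the limit of the Chern--Simons boundary term, and
\[
\int_{r\le\rho}\bigl(\langle F_A\wedge F_A\rangle-\langle F_{A'}\wedge F_{A'}\rangle\bigr)=8\pi^2\langle\mu-\gamma/2\rho,\gamma\rangle+o(1).
\]
The integral for $A'$ does not change if we replace $A_\gamma$ by another connection on the same circle bundle, pulled back from a sphere around the origin of $\R^3$. Choose one which is trivial in the section $\eps_+w^\mu$, except on $\{|z|<1,\ s<0\}$, where it is pulled back from the disc.

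The section $\varphi(\eps_-w^\mu)$ extends continuously over that disc in $w=0$. The section $\varphi(\eps_+w^\mu)$ extends continuously over the rest of the lines $w=0$, $w=\infty$ and $z=\infty$. Indeed the sections in \eqref{charts} extend, the logarithms used in patching them extend, and $lz^{-\gamma}\to1$. So $A'$ computes the second Chern number of the bundle on $\PPP$, and its integral is $8\pi^2k$.
\end{proof}

For maximal symmetry breaking $L$ is a torus, and the type is simply the degree of the reduction. We conclude by stating what the main theorem becomes in this case.

\begin{theorem}
Let $K$ be simple and simply connected. Let $\mu$ lie in the interior of the fundamental alcove, let $\gamma$ lie in the coroot lattice, and let $k\in\Z$. The following spaces are homeomorphic.

1) Framed calorons of holonomy $e^{2\pi i\mu}$, charge $\gamma$ and action $8\pi^2(k+\langle\mu,\gamma\rangle)$.

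2) Holomorphic $G$-bundles on $\PPP$ with second Chern number $k$, trivialized over $\{\infty\}\times\PP^1\cup\PP^1\times\{\infty\}$, with a based reduction of degree $\gamma$ to the Borel subgroup along $\PP^1\times\{0\}$.
\end{theorem}

Set $d_0=k$, and write $\gamma+k\vartheta^\vee=\sum_{i\ge1}d_i\alpha_i^\vee$ in terms of the simple coroots. By \cite{BFG}, the second space is non-empty exactly when all $d_i\ge0$, and is then a connected complex manifold of dimension $2\sum_{i\ge0}d_i$. So the sufficient condition of \cite{FR} for the existence of calorons is also necessary, the moduli spaces are connected, and their topology does not depend on $\mu$. For $SU(2)$ and $\gamma=\operatorname{diag}(j,-j)$, the reduction is a subbundle $\mathcal O(-j)$, and $(d_0,d_1)=(k,k+j)$ are the ranks of the Nahm data in \cite{CH1}.

\end{document}
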